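\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}

\newcommand{\EE}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb Z_{\ge0}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}

\title{A solution of the quantile share problem via repeated averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

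\begin{abstract}
Babichenko, Feldman, Holzman, and Narayan asked whether there is a constant $q>0$ such that indivisible goods can always be divided among agents with arbitrary monotone valuations so that each agent receives at least the $q$-quantile of her value under a random allocation. We prove that there is, even for unequal entitlements. The proof iterates an averaging argument resembling one that Ascoli, He, Park, and Talagrand used to bound $k$-thresholds. We also show that the best $q$ for $n$ equally entitled agents tends to $1/e$. As a further application, we prove the Erd\H{o}s Matching Conjecture on $m\ge(1+\eps)sk$ vertices whenever the uniformity $k$ and the matching number $s$ are large in terms of $\eps$ alone.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The quantile share problem of Babichenko, Feldman, Holzman, and Narayan \cite{BFHN} asks whether goods can always be divided so that nobody does much worse than she typically would under a random division. Its appeal is that it assumes nothing about the valuations except monotonicity. In this generality no positive fraction of the maximin share can be guaranteed, and work on that benchmark needs a hypothesis such as subadditivity; see \cite{Feige25,LiSun}. In this paper we solve the problem and find the optimal constant in the limit of many agents.

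We begin with some definitions. Let $X$ be a finite set of items. We write $X_p$ for the random set that keeps each item independently with probability $p$, and $\mu_p$ for its law. A family of subsets of $X$ is \emph{decreasing} if it is closed under taking subsets, and \emph{increasing} if it is closed under taking supersets. There are $n$ agents. Agent $i$ has a monotone \emph{valuation} $v_i:2^X\to\RR$ and an \emph{entitlement} $p_i>0$, where $\sum_ip_i=1$. An \emph{allocation} is a partition $(S_1,\dots,S_n)$ of $X$, with empty parts allowed.

\begin{mydef}
A set $S\sub X$ is \emph{$q$-fair} for agent $i$ if $\pr\bigl(v_i(X_{p_i})\le v_i(S)\bigr)\ge q$. An allocation is $q$-fair if each $S_i$ is $q$-fair for agent $i$. Let $q_n$ be the supremum of those $q$ for which every instance with $n$ agents, all of entitlement $1/n$, has a $q$-fair allocation.
\end{mydef}

\begin{question}[Babichenko, Feldman, Holzman, and Narayan \cite{BFHN}]\label{q:main}
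Is $\inf_nq_n>0$?
\end{question}

The question is really one about decreasing families.

\begin{prop}\label{prop:equiv}
Fix $X$, the entitlements, and $q\in(0,1]$. A $q$-fair allocation exists for all valuations if and only if, for all decreasing $\cD_1,\dots,\cD_n\sub2^X$ with $\mu_{p_i}(\cD_i)<q$, some allocation has $S_i\notin\cD_i$ for every $i$.
\end{prop}

\begin{remark}\label{rmk:tight}
As observed in \cite{BFHN}, no constant above $1/e$ is possible. With $n-1$ items and $v_i(S)=|S|$, some agent receives nothing, so $q_n\le(1-1/n)^{n-1}$.
\end{remark}

The earlier results are conditional or concern restricted versions of the question. In \cite{BFHN} it is answered for additive, unit-demand, and matroid-rank valuations, and it is shown that the rainbow version of the Erd\H{o}s Matching Conjecture would give $q_n\ge1/(2e)$. Jain, Mizgerd, and Ravichandran \cite{JMR} improved the conditional bound to $1/e$. They also proved an unconditional theorem for the weaker benchmark in which $X_{1/n}$ is replaced by $X_{c/n}$ for a small constant $c$. For the original benchmark, we know of no earlier unconditional bound that is independent of $n$.

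\subsection{Repeated averaging}

Our argument resembles the proof of the reduction theorem for $k$-thresholds of Ascoli, He, Park, and Talagrand \cite[Theorem 1.8]{AHPT}, which was motivated by Talagrand's discrete convexity conjecture. (For later work on that conjecture, which we do not need, see \cite{Li,OpenAI}.) They cut a target graph into $k$ pieces and replace a decreasing family $\cD$ by its average over a random relabeling. The average is still monotone and has mean $\mu_p(\cD)$. Markov's inequality and a union bound then show that a single relabeling handles all the pieces.

The union bound requires a failure probability of order $1/k$. Applied once to the $n$ parts of an allocation, it gives only $q_n\ge1/n$. We instead cut the agents and the items into \emph{two} pieces, pass to the averaged families, and repeat inside each piece. Monotonicity lets us apply Markov's inequality to a high moment of the average, and the losses over all rounds then have a bounded sum.

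\begin{thm}\label{thm:const}
Let $p_1,\dots,p_n>0$ have sum $1$, and let $\cD_1,\dots,\cD_n\sub2^X$ be decreasing families with $\mu_{p_i}(\cD_i)\le e^{-169}$. Then there is a partition $(S_1,\dots,S_n)$ of $X$ with $S_i\notin\cD_i$ for every $i$. Consequently, an $e^{-169}$-fair allocation exists for all monotone valuations and all entitlements.
\end{thm}

This answers Question \ref{q:main}.

\subsection{The optimal constant and applications to matchings}

For many agents with equal entitlements, we match the bound in Remark \ref{rmk:tight}.

\begin{thm}\label{thm:sharp}
For every $\delta>0$ there is $n_0$ such that the following holds for all $n\ge n_0$ and all finite $X$. If $\cD_1,\dots,\cD_n\sub2^X$ are decreasing and $\mu_{1/n}(\cD_i)\le1/e-\delta$ for each $i$, then there is a partition $(S_1,\dots,S_n)$ of $X$ with $S_i\notin\cD_i$ for every $i$. Consequently, $\lim_{n\to\infty}q_n=1/e$.
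\end{thm}

A \emph{rainbow matching} of families $\cF_1,\dots,\cF_n$ is a choice of pairwise disjoint sets $S_i\in\cF_i$. Theorem \ref{thm:sharp} gives an asymptotic form of the rainbow matching conjecture close to the perfect matching regime.

\begin{cor}\label{cor:rainbow}
For every $\delta>0$ there is $C$ such that, if $n\ge C$ and $m\ge n(k+C\sqrt k)$, then any $n$ families in $\binom{[m]}k$, each of size at least $(1-1/e+\delta)\binom mk$, have a rainbow matching.
\end{cor}

Our last result is exact. Erd\H{o}s \cite{Erdos} conjectured that, for $m\ge(s+1)k$, a family $\cF\sub\binom{[m]}k$ with no $s+1$ pairwise disjoint members satisfies
\[|\cF|\le\max\left\{\binom mk-\binom{m-s}k,\ \binom{(s+1)k-1}k\right\}.\]
Frankl \cite{Frankl13} proved this for $m\ge(2s+1)k-s$. Frankl and Kupavskii \cite{FK} proved it for $m\ge\frac53sk-\frac23s$ and $s$ larger than an absolute constant. Cao, Liu, and Zhang \cite{CLZ} treat $m\ge(k+1)s$ when $s$ is large in terms of $k$. We replace $5/3$ by $1+\eps$, with no relation assumed between $k$ and $s$.

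\begin{thm}\label{thm:EMC}
For every $\eps>0$ there is $C$ such that the following holds whenever $k,s\ge C$ and $m\ge(1+\eps)sk$. If $\cF\sub\binom{[m]}k$ has no $s+1$ pairwise disjoint members, then $|\cF|\le\binom mk-\binom{m-s}k$.
\end{thm}

The proofs of Theorems \ref{thm:sharp} and \ref{thm:EMC} turn the absence of a matching into a system of prices, and then apply a small deviation inequality. This link between matchings and sums of independent variables comes from Alon, Frankl, Huang, R\"odl, Ruci\'nski, and Sudakov \cite{AFHRRS}, who used it for fixed $k$. Our task is to make it work when the sets are arbitrarily large compared with their number.

\medskip
\paragraph{\textbf{Paper organization and conventions}} Section \ref{sec:main} proves Proposition \ref{prop:equiv} and Theorem \ref{thm:const}. Section \ref{sec:prelim} gathers tools for the other results, and Section \ref{sec:poisson} proves the small deviation inequality. Theorem \ref{thm:sharp} and Corollary \ref{cor:rainbow} are proved in Section \ref{sec:sharp}, and Theorem \ref{thm:EMC} in Section \ref{sec:EMC}. Section \ref{sec:discussion} lists what remains open.

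Inequalities between vectors are coordinatewise, $\one$ is the all-ones vector, and $|z|$ is the sum of the coordinates of $z$. We write $\Phi$ for the standard normal distribution function. Constants have not been optimized.

\section{Proofs of the reformulation and the partition theorem}\label{sec:main}

\begin{proof}[Proof of Proposition \ref{prop:equiv}]
Given valuations, let $\cD_i$ consist of the sets that are not $q$-fair for agent $i$. This family is decreasing. If it is nonempty and $S$ is a member of largest value, then $\mu_{p_i}(\cD_i)\le\pr(v_i(X_{p_i})\le v_i(S))<q$. An allocation with $S_i\notin\cD_i$ for all $i$ is $q$-fair.

Conversely, given decreasing families with $\mu_{p_i}(\cD_i)<q$, let $v_i$ be the indicator of $2^X\setminus\cD_i$. Then no member of $\cD_i$ is $q$-fair for agent $i$.
\end{proof}

The following function plays the role of the relabeling average in \cite{AHPT}.

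\begin{mydef}
For $\cD\sub2^X$, $\rho\in(0,1]$, and $U\sub X$, let $\avg_{\cD,\rho}(U)=\pr(U_\rho\in\cD)$.
\end{mydef}

The mean of $\avg_{\cD,\rho}(X_r)$ is $\mu_{r\rho}(\cD)$. For decreasing families we have a strong upper tail bound.

\begin{lem}\label{lem:tail}
Let $r,\rho\in(0,1]$ and $\alpha>\alpha'>0$. If $\cD$ is decreasing and $\mu_{r\rho}(\cD)\le e^{-\alpha^2}$, then
\[\pr\left(\avg_{\cD,\rho}(X_r)>e^{-\alpha'^2}\right)\le e^{-(\alpha-\alpha')^2/\rho}.\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:const} assuming Lemma \ref{lem:tail}]
Put $\alpha(p)=13-11p^{1/3}$, so that $2\le\alpha(p)\le13$ on $[0,1]$. We prove by induction on $n$ that the partition exists under the weaker hypothesis
\begin{equation}\label{eq:hyp}
\mu_{p_i}(\cD_i)\le e^{-\alpha(p_i)^2}\qquad\text{for every }i.
\end{equation}
If $n=1$, then $\mu_1(\cD_1)<1$, which says that $X\notin\cD_1$.

Let $n\ge2$. Split the agents into two nonempty groups, each of which is a singleton or has total entitlement at most $2/3$. To do so, separate an agent with $p_i\ge1/3$ if there is one. Otherwise add agents to the first group until its total reaches $1/3$. Let $r_1,r_2$ be the two totals. Form a partition $X=U_1\cup U_2$ by placing each item independently in $U_g$ with probability $r_g$.

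For agent $i$ in group $g$, let $\rho_i=p_i/r_g$, and say that $i$ \emph{fails} if
\[\avg_{\cD_i,\rho_i}(U_g)>e^{-\alpha(\rho_i)^2}.\]
We claim that this has probability at most $\rho_i/4$. If $i$ is alone in her group, then $\rho_i=1$, and she fails exactly when $U_g\in\cD_i$. This has probability at most $e^{-4}<1/4$. Otherwise $p_i\le2\rho_i/3$, and
\[\frac{(\alpha(p_i)-\alpha(\rho_i))^2}{\rho_i}\ge121\left(1-(2/3)^{1/3}\right)^2\rho_i^{-1/3}\ge1.9\,\rho_i^{-1/3}\ge\ln(4/\rho_i).\]
The last step holds because $\max_{x>0}x^{1/3}\ln(4/x)=3\cdot4^{1/3}/e<1.8$. Lemma \ref{lem:tail} now gives the claim.

Since $\sum_i\rho_i=2$, with probability at least $1/2$ no agent fails. Fix such a partition. Group $g$ then satisfies \eqref{eq:hyp} on the ground set $U_g$, with families $\cD_i\cap2^{U_g}$ and entitlements $\rho_i$. Applying the induction hypothesis to both groups gives the partition. The statement about fair allocations follows from Proposition \ref{prop:equiv}.
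\end{proof}

Lemma \ref{lem:tail} follows from a hypercontractive inequality for decreasing functions. It is a discrete counterpart of the restricted hypercontractivity of Nourdin, Peccati, and Yang \cite{NPY} on Poisson space.

\begin{lem}\label{lem:hyper}
Let $r,\rho\in(0,1]$, $\sigma\ge1$, and $\kappa=1+(\sigma-1)\rho$. Let $f:2^X\to[0,\infty)$ be nonincreasing under inclusion, and put $Tf(U)=\EE f(U_\rho)$. Then $\|Tf\|_{L^\sigma(\mu_r)}\le\|f\|_{L^\kappa(\mu_{r\rho})}$.
\end{lem}

\begin{proof}
First let $|X|=1$. By scaling, we may take $f(\emptyset)=1$ and $f(X)=1-x$ with $x\in[0,1]$. Since $1-\rho y\ge(1-y)^\rho$ on $[0,1]$,
\[1-(1-\rho x)^\sigma=\sigma\rho\int_0^x(1-\rho y)^{\sigma-1}\,dy\ge\sigma\rho\int_0^x(1-y)^{\kappa-1}\,dy=\frac{\sigma\rho}\kappa\bigl(1-(1-x)^\kappa\bigr).\]
As $\sigma\ge\kappa$, Bernoulli's inequality gives
\[\|Tf\|_\sigma^\sigma\le1-\frac\sigma\kappa r\rho\bigl(1-(1-x)^\kappa\bigr)\le\Bigl(1-r\rho\bigl(1-(1-x)^\kappa\bigr)\Bigr)^{\sigma/\kappa}=\|f\|_\kappa^\sigma.\]

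For larger $X$, write $T=T_1T'$, where $T_1$ acts on the first item and $T'$ on the rest. The function $T'f$ is nonincreasing in its first coordinate. The one-item case, Minkowski's inequality, and induction give, in that order,
\[\|Tf\|_\sigma\le\bigl\|\,\|T'f\|_{\kappa,\mathrm{first}}\bigr\|_{\sigma,\mathrm{rest}}\le\bigl\|\,\|T'f\|_{\sigma,\mathrm{rest}}\bigr\|_{\kappa,\mathrm{first}}\le\|f\|_\kappa.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Apply Lemma \ref{lem:hyper} to the indicator of $\cD$, with $\kappa=\alpha/\alpha'$ and $\sigma=1+(\kappa-1)/\rho$. By Markov's inequality, the probability in question is at most
\[e^{\sigma\alpha'^2}e^{-\alpha^2\sigma/\kappa}=e^{-\sigma\alpha'(\alpha-\alpha')}.\]
Finally, $\sigma\alpha'\ge(\alpha-\alpha')/\rho$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

From now on, $X=[m]$.

\subsection{Shifted families and blocks}\label{subsec:shift}

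A family is \emph{shifted} if it is closed under replacing an element of a member by a smaller element outside that member. We use the standard compression fact \cite{Frankl87,HLS}: if $\cF_1,\dots,\cF_n\sub2^{[m]}$ have no rainbow matching, then there are shifted families with no rainbow matching and with the same number of sets of each size. Equal families remain equal under this operation.

\begin{lem}\label{lem:prefix}
Let $\cF_1,\dots,\cF_n$ be shifted. If there are sets $S_i\in\cF_i$ such that
\begin{equation}\label{eq:prefix}
\sum_{i=1}^n|S_i\cap[j]|\le j
\end{equation}
for all $j\in[m]$, then the families have a rainbow matching.
\end{lem}

\begin{proof}
List the pairs $(x,i)$ with $x\in S_i$ in nondecreasing order of $x$. By \eqref{eq:prefix}, the $r$-th pair $(x,i)$ has $x\ge r$. Replace that element of $S_i$ by $r$. The new sets are disjoint, and each arises by moving elements weakly to the left while keeping their order. Hence each lies in its family.
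\end{proof}

Given positive integers $K$ and $n$, set
\[d=K^2,\qquad b=\lfloor n/K\rfloor,\qquad J=(d+1)b,\qquad B_\ell=\{\ell b+1,\dots,(\ell+1)b\}\quad(0\le\ell\le d).\]
For $n$ large in terms of $K$, we have $Kn\le J\le(K+1)n$. The \emph{type} of a set $S$ is $z(S)=(|S\cap B_\ell|)_{\ell=1}^d$. For fixed $K$ and $m\ge J$, the total variation distance between $z(X_p)$ and a vector of $d$ independent Poisson variables of mean $np/K$ is $O_K(1/n)$, uniformly in $p\le1/n$.

\begin{obs}\label{obs:blocks}
If $S_1,\dots,S_n$ avoid $B_0$ and $\sum_iz(S_i)\le b\one$, then \eqref{eq:prefix} holds for all $j\le J$. Indeed, for $j\in B_\ell$ its left side is at most $\ell b$.
\end{obs}

\subsection{Rounding and prices}

\begin{lem}\label{lem:prices}
Let $P_1,\dots,P_n$ be nonempty finite subsets of $[-L,L]^{d+1}$, with points written as $(z,u)\in\RR^d\times\RR$. Let $\theta,\xi\in\RR$, and put $C=2(d+1)L$. Then at least one of the following holds:
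\begin{enumerate}
\item[(i)] there are $(z_i,u_i)\in P_i$ with $\sum_iz_i\le(n\theta+C)\one$ and $\sum_iu_i\ge n\xi-C$;
\item[(ii)] there are $i$ and $a\in[0,\infty)^d$ such that $u-\xi<a\cdot(z-\theta\one)$ for all $(z,u)\in P_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P=\frac1n\sum_i\operatorname{conv}P_i$ and $Q=\{(z,u):z\le\theta\one,\ u\ge\xi\}$. Suppose they have a common point. By the Shapley--Folkman lemma \cite{Starr}, it is an average of points of the sets $\operatorname{conv}P_i$, all but at most $d+1$ of which lie in $P_i$. Replacing the exceptions by arbitrary points of their sets $P_i$ gives (i).

Otherwise, strict separation gives $a\ge0$ and $c\ge0$ such that $c(u-\xi)-a\cdot(z-\theta\one)<0$ on $P$. Since $P$ is compact, we may increase $c$ slightly and rescale to get $c=1$. The maximum of this affine function over $P$ is the average of its maxima over the $P_i$. One of those is negative, which is (ii).
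\end{proof}

\subsection{Gaussian tools}

We use the following case of Borell's extension of the Ehrhard inequality.

\begin{thm}[Borell \cite{Borell}]\label{thm:Borell}
Let $\gamma$ be a nondegenerate centered Gaussian measure on $\RR^N$. If $A$, $B$, and $A+B$ are Borel sets of positive measure, then $\Phi^{-1}(\gamma(A+B))\ge\Phi^{-1}(\gamma(A))+\Phi^{-1}(\gamma(B))$.
\end{thm}

We also need a one-sided coupling whose error does not grow with time.

\begin{lem}\label{lem:coupling}
For every $\xi>0$ there is $R$ such that the following holds for all $p\in(0,1)$. A random walk $(Y_t)$ with Bernoulli$(p)$ steps can be coupled with a random walk $(W_t)$ with centered Gaussian steps of variance $p(1-p)$, both started at $0$, so that
\[\pr(Y_t-pt\le W_t+R\text{ for all }t)\ge1-\xi.\]
\end{lem}

\begin{proof}
Let $v=p(1-p)$. By Skorokhod's embedding, $Y_t-pt=B(\tau_t)$ for a standard Brownian motion $B$ and stopping times $\tau_t$. Their increments are independent, with mean $v$ and second moment $O(v)$. For each integer $r\ge0$, Kolmogorov's inequality gives
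\[\pr\Bigl(\max_{tv\le2^r}|\tau_t-tv|>C2^{0.6r}\Bigr)=O(C^{-2}2^{-0.2r}).\]
Summing over $r$, we find $C_1=C_1(\xi)$ such that, with probability at least $1-\xi/3$, we have $|\tau_t-tv|\le C_1(1+tv)^{0.6}$ for all $t$.

By the reflection principle and the Borel--Cantelli lemma, the supremum of $|B(y)-B(x)|/(1+x)^{0.4}$ over $x,y\ge0$ with $|y-x|\le C_1(1+x)^{0.6}$ is almost surely finite. So there is $C_2=C_2(\xi)$ such that, with probability at least $1-2\xi/3$,
\[Y_t-pt\le B(tv)+C_2(1+tv)^{0.4}\qquad\text{for all }t.\]

For $R\ge C_2$, put $\psi(x)=\max\{C_2(1+x)^{0.4}-R,0\}$. Then $\psi(0)=0$, and $\int_0^\infty\psi'(x)^2\,dx\to0$ as $R\to\infty$. By the Cameron--Martin theorem and Pinsker's inequality, for large $R$ the law of $B+\psi$ is within $\xi/3$ of Wiener measure in total variation. Take a Brownian motion $B'$ that equals $B+\psi$ with probability at least $1-\xi/3$, and let $W_t=B'(tv)$.
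\end{proof}

\subsection{Families with small matching number}

Let $\partial\cF$ be the family of sets obtained by deleting one element from a member of $\cF$.

\begin{thm}[Frankl \cite{Frankl13}]\label{thm:Frankl}
Suppose $\cF\sub\binom{[m]}k$ has no $s+1$ pairwise disjoint members. Then $|\cF|\le s|\partial\cF|$. If $m\ge(2s+1)k-s$, then also $|\cF|\le\binom mk-\binom{m-s}k$.
\end{thm}

For $m\ge2k$, the nontrivial normalized eigenvalues of the Kneser graph on $\binom{[m]}k$ are at most $k/(m-k)$ in absolute value \cite{Lovasz}. Hence, if $\cH\sub\binom{[m]}k$ has density $\alpha$ and $(A,A')$ is a uniformly random pair of disjoint $k$-sets, then
\begin{equation}\label{eq:kneser}
\pr(A,A'\in\cH)\le\alpha^2+\frac{\alpha k}{m-k}.
\end{equation}

\section{A small deviation inequality for Poisson sums}\label{sec:poisson}

\begin{prop}\label{prop:poisson}
Let $Z=(Z_1,\dots,Z_d)$ have independent Poisson coordinates, let $a\in[0,\infty)^d$, and suppose $\lambda:=\EE[a\cdot Z]\le1$.
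\begin{enumerate}
\item[(a)] We have $\pr(a\cdot Z\ge1)\le1-e^{-\lambda}$.
\item[(b)] Let $\eps,\eta\in(0,1/2]$ and $1/3\le\lambda\le1-\eps$. Call $\ell$ \emph{heavy} if $a_\ell>1-\eta$. Then
\[\pr(a\cdot Z\ge1)+\frac{\eps\eta^2}{100}\,\pr(a\cdot Z\ge1\text{ and }Z_\ell=0\text{ for all heavy }\ell)\le1-e^{-\lambda}.\]
\end{enumerate}
\end{prop}

Part (a) is not new. For $\lambda=1$ it is the Poisson limit of Feige's conjecture \cite{Feige06}, which was deduced in \cite{FHWYZZ,NW} from a theorem of Vlassis and Thomas \cite{VT}. We need the stability statement (b) as well, so we give a complete proof. The comparison with chains below, and the idea of inserting a letter into a chain, are from \cite{VT}; we adapt them to continuous time. Finishing by log-concavity follows \cite{FHWYZZ,NW}.

We may assume $\lambda>0$ and discard the coordinates with $a_\ell=0$. Let $E,E_1,E_2,\dots$ be independent exponential variables of mean $1$. For an infinite word $w=(\ell_1,\ell_2,\dots)$ over $[d]$, put
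\[y_j=a_{\ell_j},\qquad T_j=\sum_{i\le j}y_iE_i,\qquad z_j=\sum_{i\le j}\mathbf e_{\ell_i},\]
where $\mathbf e_\ell$ is the $\ell$-th unit vector. The \emph{chain} of $w$ is the process with $Z^w(t)=z_j$ for $T_j\le t<T_{j+1}$.

\begin{lem}\label{lem:chain}
For every bounded $h:\NN^d\to\RR$, we have $\EE h(Z)\le\sup_w\EE h(Z^w(\lambda))$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:poisson} assuming Lemma \ref{lem:chain}]
Fix a word $w$. Let $j$ be the first index with $a\cdot z_j\ge1$, and put $T=T_j$. Then $\EE T\ge1$, and $a\cdot Z^w(\lambda)\ge1$ exactly when $T\le\lambda$.

The density of $T$ is log-concave, so $\Lambda(t)=-\ln\pr(T>t)$ is convex. Since $\Lambda(T)$ is exponential with mean $1$, Jensen's inequality gives $\Lambda(\EE T)\le1$. Therefore
\begin{equation}\label{eq:hazard}
\Lambda(t)\le t/\EE T\qquad(0\le t\le\EE T).
\end{equation}
In particular $\pr(T\le\lambda)\le1-e^{-\lambda}$, and Lemma \ref{lem:chain} gives (a).

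For (b), let $c=\eps\eta^2/100$. Let $h(z)$ be $0$ if $a\cdot z<1$. Otherwise let it be $1+c$ if $z$ vanishes on all heavy coordinates, and $1$ if not. We must show that $\EE h(Z^w(\lambda))\le1-e^{-\lambda}$. If one of the first $j$ letters is heavy, this expectation equals $\pr(T\le\lambda)$ and we are done.

Suppose none is heavy. Then $T$ splits into two independent subsums, each of mean at least $\eta/2$: take a single term of mean at least $\eta/2$ if there is one, and otherwise collect terms until their mean reaches $\eta/2$. Applying \eqref{eq:hazard} to both subsums at $t_0=\eta^2/16$ gives $\pr(T\le t_0)\le(2t_0/\eta)^2=t_0/4$. Thus $\Lambda(t_0)\le t_0/2$. Since $\Lambda(1)\le1$, convexity on $[t_0,1]$ yields $\Lambda(\lambda)\le\lambda-\eps t_0/2$. Hence
\[\EE h(Z^w(\lambda))\le\pr(T\le\lambda)+c\le1-e^{-\lambda}-\frac{\eps t_0}{2e}+c\le1-e^{-\lambda}.\qedhere\]
\end{proof}

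\begin{proof}[Proof of Lemma \ref{lem:chain}]
For every $w$, the variable $|Z^w(\lambda)|$ is dominated by a Poisson variable of mean $\lambda/\min_\ell a_\ell$. So by truncation we may assume that $h(z)=0$ for $|z|\ge L$.

Let $r_\ell=\EE Z_\ell/\lambda$, so that $\sum_\ell r_\ell a_\ell=1$. Let $Z(t)$ consist of independent Poisson processes with rates $r_\ell$. For $0\le t\le\lambda$, define
\[u_t(z)=\EE h(z+Z(\lambda-t)),\qquad G_w(t)=\EE u_t(Z^w(t)),\qquad M(t)=\max_wG_w(t).\]
The function $u_t$ vanishes for $|z|\ge L$, so $G_w$ depends only on the first $L$ letters of $w$. Thus $M$ is a maximum of finitely many smooth functions. The lemma asserts that $M(0)\le M(\lambda)$. It suffices to show that $G_w'(t)\ge0$ whenever $0<t<\lambda$ and $w$ attains $M(t)$.

Fix such $t$ and $w$, and let $f_j$ be the density of $T_j$. If $V\ge0$ is independent of $E$ and $x>0$, then $\pr(V\le t<V+xE)$ equals $x$ times the density of $V+xE$ at $t$. In particular,
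\begin{equation}\label{eq:state}
\pr(Z^w(t)=z_{j-1})=y_jf_j(t).
\end{equation}
Put $\Delta_j=u_t(z_j)-u_t(z_{j-1})$ and $\Delta_j^\ell=u_t(z_{j-1}+\mathbf e_\ell)-u_t(z_{j-1})$. We have $G_w(t)=u_t(0)+\sum_j\pr(T_j\le t)\Delta_j$ and $\partial_tu_t(z_{j-1})=-\sum_\ell r_\ell\Delta_j^\ell$. Together with \eqref{eq:state}, these give
\begin{equation}\label{eq:deriv}
G_w'(t)=\sum_\ell r_\ell\sum_{j=1}^Lf_j(t)c_j^\ell,\qquad\text{where }c_j^\ell=a_\ell\Delta_j-y_j\Delta_j^\ell.
\end{equation}

Fix $\ell$, and let $g_j$ be the density of $T_j+a_\ell E$. Let $w^j$ be the word obtained by inserting $\ell$ just before the $j$-th letter of $w$. The words $w^j$ and $w^{j+1}$ differ by swapping two adjacent letters. At time $t$, the chain of $w^j$ is at $z_{j-1}+\mathbf e_\ell$ with probability $y_jg_j(t)$, while the chain of $w^{j+1}$ is at $z_j$ with probability $a_\ell g_j(t)$. Apart from these intermediate states and $z_{j-1}$, the two laws agree. Therefore $G_{w^{j+1}}(t)-G_{w^j}(t)=g_j(t)c_j^\ell$. Since $G_{w^{L+1}}=G_w$ and $w$ is optimal,
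\begin{equation}\label{eq:tails}
\sum_{j=i}^Lg_j(t)c_j^\ell=G_w(t)-G_{w^i}(t)\ge0\qquad(1\le i\le L).
\end{equation}

Next, $f_j$ is log-concave, so $f_{j+1}(x)/f_j(x)=\EE[f_j(x-y_{j+1}E)/f_j(x)]$ is nondecreasing in $x>0$. It follows that $f_j(t-x)/f_j(t)$ is nonincreasing in $j$ for each $x\in(0,t)$. Hence so is $g_j(t)/f_j(t)=\EE[f_j(t-a_\ell E)/f_j(t)]$. The weights $f_j(t)/g_j(t)$ are thus positive and nondecreasing in $j$. Summation by parts and \eqref{eq:tails} now show that each inner sum in \eqref{eq:deriv} is nonnegative.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

We may assume $\delta<1/e$. Put $\xi=\delta/7$ and $p=1/n$. It suffices to find a rainbow matching of the families $\cI_i=2^X\setminus\cD_i$, since they are increasing and any leftover items can be given to agent $1$. The proof has three steps. We first replace the early items by a Poisson vector and the remaining items by a Gaussian walk. We then use prices to choose a type for each agent. Finally, we choose walks that sum to zero.

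Let $R$ be given by Lemma \ref{lem:coupling}. For an integer $K$, use the notation of Section \ref{subsec:shift}, set $\theta=(1-K^{-2/3})/K$, and let $Z$ consist of $d$ independent Poisson variables of mean $\theta$. Changing these means to $1/K$ changes the law of $Z$ by $O(K^{-1/6})$ in total variation, by Pinsker's inequality. Fix $K$ so that this change is at most $\xi/2$, and so that $K\ge1/\xi$ and $K^{1/3}\ge R+1$. Then fix $L\ge\Phi^{-1}(1-\xi)$ with $\pr(|Z|>L)\le\xi$. Let $n$ be large in terms of these constants.

By adding items on which no family depends, we may assume $N:=m-J\ge1$. By compression, we may then assume that the $\cI_i$ are shifted. They still satisfy $\mu_p(\cI_i)\ge1-1/e+7\xi$.

\medskip\noindent\textbf{Step 1 (Gaussian model).} Let $\gamma$ be the law of $(W_1,\dots,W_N)$ from Lemma \ref{lem:coupling}. For $z\in\NN^d$ with $|z|\le L$, let $A_i(z)$ be the set of $w\in\RR^N$ for which some $S\in\cI_i$ satisfies
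\begin{equation}\label{eq:A}
S\cap B_0=\emptyset,\qquad z(S)=z,\qquad|S\cap(J,J+t]|\le t/n+w_t+R\quad\text{for all }t\in[N].
\end{equation}
This set is a finite union of translates of the closed positive orthant. Put $h_i(z)=\gamma(A_i(z))$. The items after $J$ are independent of the earlier ones, so Lemma \ref{lem:coupling} gives
\[\pr\bigl(X_p\in\cI_i\bigm|X_p\cap B_0=\emptyset,\ z(X_p)=z\bigr)\le h_i(z)+\xi.\]
Now $X_p$ meets $B_0$ with probability at most $\xi$. The law of $z(X_p)$ is within $\xi$ of that of $Z$, and $\pr(|Z|>L)\le\xi$. Therefore
\begin{equation}\label{eq:model}
\EE\bigl[h_i(Z);\ |Z|\le L\bigr]\ge\mu_p(\cI_i)-4\xi\ge1-1/e+3\xi.
\end{equation}

\medskip\noindent\textbf{Step 2 (Choosing the types).} Apply Lemma \ref{lem:prices} to the sets
\[P_i=\Bigl\{\bigl(z,\ \Phi^{-1}(\min\{h_i(z),1-\xi\})\bigr):|z|\le L,\ h_i(z)\ge\xi\Bigr\},\]
which are nonempty by \eqref{eq:model}. Suppose (ii) holds for some $i$ and $a$. Since $\Phi$ is $1$-Lipschitz,
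\[h_i(z)\le\Phi\bigl(a\cdot(z-\theta\one)\bigr)+2\xi\qquad\text{whenever }|z|\le L.\]
Let $G$ be a standard normal variable independent of $Z$. Then \eqref{eq:model} implies
\[\pr\bigl(a\cdot(Z-\EE Z)+G>0\bigr)\ge1-1/e+\xi.\]
On the other hand, $G$ is a limit in distribution of variables $(\Pi_M-M)/\sqrt M$, where $\Pi_M$ is Poisson with mean $M$ and independent of $Z$. By Proposition \ref{prop:poisson}(a), rescaled so that $\lambda=1$, the variable $a\cdot Z+\Pi_M/\sqrt M$ exceeds its mean with probability at most $1-1/e$. Letting $M\to\infty$ gives a contradiction.

So (i) holds. As $n$ is large, $n\theta+C\le b$ and $d(n\theta+C)=Kn-K^{1/3}n+dC\le J-nR$. We obtain types $z_1,\dots,z_n$ with
\begin{equation}\label{eq:types}
\sum_iz_i\le b\one,\qquad\sum_i|z_i|\le J-nR,\qquad\sum_i\Phi^{-1}(h_i(z_i))>0.
\end{equation}

\medskip\noindent\textbf{Step 3 (Choosing the walks).} Write $A_i=A_i(z_i)$. Repeated use of Theorem \ref{thm:Borell}, together with \eqref{eq:types}, gives
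\[\gamma(A_1+\dots+A_{n-1})\ge\Phi\Bigl(\sum_{i<n}\Phi^{-1}(\gamma(A_i))\Bigr)>1-\gamma(A_n)=1-\gamma(-A_n).\]
Hence there are $w^i\in A_i$ with $\sum_iw^i=0$. Let $S_i\in\cI_i$ satisfy \eqref{eq:A} for $z_i$ and $w^i$. Observation \ref{obs:blocks} gives \eqref{eq:prefix} for $j\le J$. For $j=J+t$, we have
\[\sum_i|S_i\cap[J+t]|\le(J-nR)+\Bigl(t+\sum_iw_t^i+nR\Bigr)=J+t.\]
Lemma \ref{lem:prefix} now provides a rainbow matching. The limit $q_n\to1/e$ follows from Proposition \ref{prop:equiv} and Remark \ref{rmk:tight}.\qed

\begin{proof}[Proof of Corollary \ref{cor:rainbow}]
By Chebyshev's inequality, $\pr(|X_{1/n}|<k)\le(1+C)/C^2$, which is at most $\delta/2$ for large $C$. Given that $|X_{1/n}|\ge k$, a random $k$-subset of $X_{1/n}$ is uniform on $\binom{[m]}k$. So the increasing family generated by each given family has $\mu_{1/n}$-measure at least $1-1/e+\delta/2$. Apply Theorem \ref{thm:sharp} to the complements.
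\end{proof}

\section{Stability and proof of Theorem \ref{thm:EMC}}\label{sec:EMC}

The main ingredient says that a nearly extremal family has almost no mass away from the first $n$ items.

\begin{lem}\label{lem:stability}
For all $\eps,\beta\in(0,1/2]$ there are $\delta>0$ and $n_0$ such that the following holds. Let $n\ge n_0$ and $\lambda:=np\in[1/3,1-\eps]$. Let $\cI\sub2^{[m]}$ be increasing and shifted, with no $n$ pairwise disjoint members. If $\mu_p(\cI)\ge1-e^{-\lambda}-\delta$, then
\[\pr(X_p\in\cI\text{ and }X_p\cap[n]=\emptyset)\le\beta.\]
\end{lem}

The deduction of the theorem follows the scheme of Frankl \cite{Frankl13}, with the second moment estimate of Frankl and Kupavskii \cite{FK}. Lemma \ref{lem:stability} is what allows that scheme to reach $1+\eps$.

\begin{proof}[Proof of Theorem \ref{thm:EMC} assuming Lemma \ref{lem:stability}]
We may assume that $\eps\le1/2$ and that $\cF$ is shifted. By Theorem \ref{thm:Frankl}, we may assume $m\le(2s+1)k$. Suppose that $|\cF|>\binom mk-\binom{m-s}k$, so that $\cF$ has density at least $1-e^{-sk/m}$. Set
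\[\kappa=\eps/4,\qquad\beta=\kappa^3/36,\qquad Y=[m]\setminus[s+1],\qquad\cF_0=\cF\cap\binom Yk.\]
All terms $o(1)$ below tend to $0$ as $\min\{k,s\}\to\infty$.

\medskip\noindent\textbf{Step 1 ($\cF_0$ is sparse).} Let $n=s+1$ and $p=(1+k^{-1/3})k/m$. Then $np=sk/m+o(1)$, and $np$ lies in $[1/3,1-\eps/2]$. The increasing family $\cI$ generated by $\cF$ is shifted and has no $n$ pairwise disjoint members.

By Chebyshev's inequality, $|Y_p|\ge k$ with probability $1-o(1)$. Passing to a random $k$-subset, as in the proof of Corollary \ref{cor:rainbow}, gives $\mu_p(\cI)\ge1-e^{-np}-o(1)$ and
\[\pr(X_p\in\cI,\ X_p\cap[n]=\emptyset)\ge(1-p)^n\left(|\cF_0|\Big/\binom{|Y|}k-o(1)\right).\]
Since $(1-p)^n\ge1/4$, Lemma \ref{lem:stability} with parameters $\eps/2$ and $\beta/5$ yields $|\cF_0|\le\beta\binom{|Y|}k$.

\medskip\noindent\textbf{Step 2 (A random relabeling).} Let $N=\binom{|Y|}{k-1}$. For $j\in[s+1]$, put $\cF_j=\{A\in\binom Y{k-1}:A\cup\{j\}\in\cF\}$. Since $\cF$ is shifted, $\cF_1\supseteq\dots\supseteq\cF_{s+1}\supseteq\partial\cF_0$. Every set with at least two elements in $[s+1]$ meets $[s]$. Comparing $\cF$ with the family of all $k$-sets that meet $[s]$, we reach a contradiction once we show that
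\begin{equation}\label{eq:goal}
\sum_{j=1}^s(N-|\cF_j|)-|\cF_{s+1}|\ge|\cF_0|.
\end{equation}

By Theorem \ref{thm:Frankl}, there is $\cH\sub\cF_{s+1}$ with $|\cH|=\lceil|\cF_0|/s\rceil$. Put $\alpha=|\cH|/N$ and $t=\lfloor|Y|/(k-1)\rfloor$. For large $k$ and $s$ we have $(1+2\kappa)s+1\le t\le3s$. Also $\binom{|Y|}k\le3sN$ and $N\ge s$, so Step 1 gives
\begin{equation}\label{eq:talpha}
t\alpha\le9\beta s+3.
\end{equation}

Fix $t$ disjoint $(k-1)$-subsets of $Y$, and apply a uniformly random permutation of $Y$ to them. Let $x_j$ count the images in $\cF_j$, and let $x$ count those in $\cH$. Define
\[D=\sum_{j=1}^s(t-x_j)-x_{s+1}.\]
If $x_j\ge s+2-j$ for every $j$, we could greedily pick distinct images in $\cF_{s+1},\cF_s,\dots,\cF_1$, and obtain $s+1$ disjoint members of $\cF$. Hence $x_{s+1-r}\le r$ for some $0\le r\le s$. As the families are nested, $x\le r$ and $D\ge r(t-1-r)\ge0$.

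If $r\le\kappa s$, this gives $D\ge(1+\kappa)sx$. If $r>\kappa s$, it gives $D\ge2\kappa^2s^2$. So $D\ge(1+\kappa)sx$ whenever $x\le\kappa^2s$, and in all cases
\[D\ge(1+\kappa)s\left(x-\frac{x^2}{\kappa^2s}\right).\]
We have $\EE x=t\alpha$. By \eqref{eq:kneser}, applied to $(k-1)$-subsets of $Y$,
\[\EE x^2\le t\alpha+t(t-1)\left(\alpha^2+\frac\alpha{t-1}\right)\le t\alpha(2+t\alpha).\]
By \eqref{eq:talpha}, $2+t\alpha\le\kappa^3s/2$ for large $s$. Therefore $\EE D\ge(1+\kappa)(1-\kappa/2)st\alpha\ge st\alpha$. The left side of \eqref{eq:goal} equals $(N/t)\EE D$, so it is at least $s|\cH|\ge|\cF_0|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stability}]
Let $\eta=\beta/4$, $c=\eps\eta^2/200$, and $\delta=c\beta/10$. Take $K$ large in terms of these constants, and then $n$ large in terms of $K$. Use the notation of Section \ref{subsec:shift}. We may assume $m\ge J$: adding items at the end, on which $\cI$ does not depend, keeps $\cI$ shifted because it is increasing.

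Call $S$ \emph{typical} if $S\cap B_0=\emptyset$ and $|S\cap[j]|\le j/n$ for all $j\ge J$. The second condition holds if $|S\cap[(r+1)n]|\le r$ for all integers $r\ge K$. For $S=X_p$, the Chernoff bound shows that the $r$-th of these inequalities fails with probability $e^{-\Omega(\eps^2r)}$. So $X_p$ is typical with probability at least $1-\delta$. In particular, $\cI$ has typical members.

Apply Lemma \ref{lem:prices} with $\theta=(1-1/K)/K$, $\xi=0$, $L=K+1$, and every $P_i$ equal to
\[\{(z(S),0):S\in\cI\text{ is typical}\}.\]
In case (i), there are typical $S_1,\dots,S_n\in\cI$ with $\sum_iz(S_i)\le b\one$. They satisfy \eqref{eq:prefix} for $j\le J$ by Observation \ref{obs:blocks}, and for $j\ge J$ by typicality. By Lemma \ref{lem:prefix}, this contradicts the hypothesis on $\cI$. So (ii) holds, necessarily with $a\ne0$. After rescaling,
\[\theta|a|=1\qquad\text{and}\qquad a\cdot z(S)\ge1\quad\text{for every typical }S\in\cI.\]

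Let $Z$ consist of $d$ independent Poisson variables of mean $\lambda/K$. Its law is within $\delta$ of that of $z(X_p)$. The mean of $a\cdot Z$ is $\lambda'=\lambda/(1-1/K)$, which lies in $[1/3,1-\eps/2]$ and is at most $\lambda+\delta$. Let $H$ be the union of the blocks $B_\ell$ with $a_\ell>1-\eta$. Proposition \ref{prop:poisson}(b), applied with $\eps/2$, gives
\[\mu_p(\cI)+c\,\pr(X_p\in\cI,\ X_p\cap H=\emptyset)\le1-e^{-\lambda'}+2(1+c)\delta\le1-e^{-\lambda}+4\delta.\]
Thus $\pr(X_p\in\cI,\ X_p\cap H=\emptyset)\le5\delta/c=\beta/2$.

The same bound holds with $H$ replaced by the initial segment $[|H|]$. Indeed, the order-preserving bijection from $[m]\setminus[|H|]$ to $[m]\setminus H$ moves every element weakly to the left, so it maps members of $\cI$ to members of $\cI$. Finally,
\[|H|\le\frac b{\theta(1-\eta)}\le(1+2\eta)n,\]
so $X_p$ meets $[|H|]\setminus[n]$ with probability at most $2\eta=\beta/2$. The lemma follows.
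\end{proof}

\section{Discussion and open problems}\label{sec:discussion}

Theorems \ref{thm:const} and \ref{thm:sharp} show that $q_n$ is bounded away from zero and tends to $1/e$. They do not determine $q_n$ for a given $n$. The rounding in Lemma \ref{lem:prices} alters the choices of a bounded number of agents, which is harmless only when $n$ is large. The exact question, raised in essence in \cite{BFHN}, is therefore still open.

\begin{question}
Is $q_n=(1-1/n)^{n-1}$ for every $n\ge2$?
\end{question}

For unequal entitlements we have only the small constant of Theorem \ref{thm:const}. In the proof of Theorem \ref{thm:sharp}, all agents share the same blocks and the same Gaussian measure, and this fails when the entitlements lie on many different scales.

\begin{question}
Does a $(1/e-o(1))$-fair allocation always exist as $\max_ip_i\to0$?
\end{question}

Theorem \ref{thm:EMC} does not settle the Erd\H{o}s Matching Conjecture. It says nothing about small $k$ or $s$, or about $m<(1+\eps)sk$. The linear slack is used twice: to make most sets typical in Lemma \ref{lem:stability}, and to make $t-s$ proportional to $s$ in the final averaging. Corollary \ref{cor:rainbow} shows that the conjectured density remains asymptotically correct much closer to the perfect matching regime. It would be interesting to make that statement exact.

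\end{document}
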